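\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{conjecture}{Poisson Lifting}
\newtheorem*{theorem1}{Theorem 1}
\newtheorem*{theorem2}{Theorem 2}
\newtheorem*{corollary3}{Corollary 3}
\newtheorem*{lemma2a}{Lemma 2a}
\newtheorem*{lemma2b}{Lemma 2b}
\newtheorem*{lemma31a}{Lemma 3.1a (Unfolding)}
\newtheorem*{lemma31b}{Lemma 3.1b (Sparse sets of traces)}
\newtheorem*{lemma32}{Lemma 3.2}
\newtheorem*{proposition33}{Proposition 3.3}
\newtheorem*{proposition41}{Proposition 4.1}
\theoremstyle{remark}
\newtheorem*{note}{Note}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Collisions in strong approximation for $\SL_2(\Z)$}
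\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We count the pairs of matrices in $\SL_2(\Z)$ of norm at most $R$ which are congruent modulo $q$, obtaining the asymptotic formula of the random model from $R=q^{1+\varepsilon}$ on. At the critical radius $R\asymp q^{3/2}$ of Sarnak's lifting theorem, the number of lifts therefore has Poisson variance. A sieve bound then shows that a positive proportion of the residue classes have no lift at the pigeonhole radius.
\end{abstract}
\maketitle

\section{Introduction and statement of results}
This paper concerns the \textit{collision sums}
\begin{equation*}
S(W):=\sum_{\substack{\gamma_1\neq\gamma_2\in \SL_2(\Z)\\ \gamma_1\equiv\gamma_2\ (\mathrm{mod}\ q)}}W\Big(\frac{\gamma_1}{R},\frac{\gamma_2}{R}\Big),
\end{equation*}
where $W$ is a fixed continuous function of compact support on $M_2(\R)\times M_2(\R)$. Upper bounds for $S(W)$ which lose a factor $q^\varepsilon$ underlie the optimal form of strong approximation. Our aim is an asymptotic formula, with no averaging over the modulus or over the shape of the region.

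\subsection{Optimal lifting}
Put $G=\SL_2(\R)$, $\Gamma=\SL_2(\Z)$ and $G_q=\SL_2(\Z/q\Z)$, so that
\begin{equation*}
|G_q|=q^3/c_q,\qquad c_q:=\prod_{p\mid q}(1-p^{-2})^{-1}.
\end{equation*}
Normalize Haar measure so that it induces a probability measure $m$ on $X=\Gamma\backslash G$. Fix any norm $\|\cdot\|$ on $M_2(\R)$ and let $B_R=\{\gamma\in\Gamma:\|\gamma\|\le R\}$. Then $|B_R|$ is asymptotic to the volume of the corresponding ball in $G$, and hence to a constant times $R^2$ ([D-R-S], [Ma]). For $\alpha\in G_q$ let $N(\alpha)$ be the number of its lifts in $B_R$. The mean of $N$ is
\begin{equation*}
\lambda:=|B_R|/|G_q|\asymp R^2/q^3 .
\end{equation*}

Sarnak [Sa] proved that $N(\alpha)\ge1$ for almost all $\alpha$ once $R\ge q^{3/2+\varepsilon}$. The proof rests on a counting bound of the kind introduced in [S-X], and the general mechanism is described in [G-K]. The analogue for $\SL_n$ was established in [A-B], [J-K] and [A-B-N], and the problem of lifting every class was treated in [K-V]. Because of the factor $q^\varepsilon$, these results do not describe the transition at $\lambda\asymp 1$. If reduction modulo $q$ behaved like a random map, we would have the following.

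\begin{conjecture}
If $q\to\infty$ and $\lambda\to\lambda_0$, then the proportion of $\alpha\in G_q$ with $N(\alpha)=j$ tends to $e^{-\lambda_0}\lambda_0^j/j!$.
\end{conjecture}

The first test of this prediction is the second moment of $N$. Size bounds on the spectral side do not determine it, even under Selberg's eigenvalue conjecture, because at $\lambda\asymp1$ the tempered spectrum contributes as much as the constant function.

\subsection{Main results}
In \S3 we show that colliding pairs occur with the frequency and the distribution of independent pairs.

\begin{theorem1}
Fix $W$ and $\varepsilon>0$. As $q\to\infty$ through all integers, uniformly for $q^{1+\varepsilon}\le R\le q^{1/\varepsilon}$,
\begin{equation*}
S(W)=\frac1{|G_q|}\iint_{G\times G}W\Big(\frac{g_1}R,\frac{g_2}R\Big)\,dg_1\,dg_2+o\Big(\frac{R^4}{q^3}\Big).
\end{equation*}
In particular, in the same range,
\begin{equation}\label{second}
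\frac1{|G_q|}\sum_{\alpha\in G_q}N(\alpha)(N(\alpha)-1)\sim\lambda^2 .
\end{equation}
\end{theorem1}

One gets \eqref{second} by placing the indicator function of a product of two balls between continuous functions. The exponent $1$ in the range of $R$ is best possible, since $B_R$ contains no collisions when $R/q$ is small.

A second moment could be carried by a few classes with very many lifts. To see that the collisions are spread out, we bound a sum over triples with a sieve. This gives the following, proved in \S4.

\begin{theorem2}
For each $\delta>0$ there is a constant $C$, depending only on $\delta$ and the norm, such that if $q\to\infty$ and $\lambda\to\lambda_0\in(0,\infty)$, then
\begin{equation*}
\liminf\ \frac1{|G_q|}\sum_{N(\alpha)\ge2}N(\alpha)\ \ge\ \frac{(1-\delta)\lambda_0^2}{1+C\lambda_0}.
\end{equation*}
\end{theorem2}

Pass to a subsequence along which the proportion of classes with exactly $j$ lifts has a limit $\pi_j$ for every $j$. By \eqref{second} we have $\sum j\pi_j=\lambda_0$ and $\sum j(j-1)\pi_j\le\lambda_0^2$. Hence $\lambda_0^2\le(1-\pi_0)(\lambda_0+\lambda_0^2)$ by Cauchy's inequality. Also
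\begin{equation*}
\lambda_0-(1-\pi_0)\ge\frac12\sum_{j\ge2}j\pi_j,\qquad \sum_{j\ge3}j(j-2)\pi_j\le\lambda_0^2-\sum_{j\ge2}j\pi_j .
\end{equation*}
By Theorem 2 the last expression is at most $(\delta+C\lambda_0)\lambda_0^2$. For small $\lambda_0$ this determines $\pi_2$, and then $\pi_1$ and $\pi_0$, to second order. We arrive at the following.

\begin{corollary3}
If $q\to\infty$ and $\lambda\to\lambda_0\in(0,\infty)$, then the variance of $N$ tends to $\lambda_0$. Every limit law $(\pi_j)$ satisfies
\begin{equation*}
\frac{\lambda_0}{1+\lambda_0}\le 1-\pi_0\le\lambda_0-\frac{c\lambda_0^2}{1+\lambda_0},
\end{equation*}
with $c>0$ depending only on the norm. As $\lambda_0\to0$ we have, uniformly over the limit laws,
\begin{equation*}
\sum_{j\ge0}\Big|\pi_j-e^{-\lambda_0}\frac{\lambda_0^j}{j!}\Big|=o(\lambda_0^2).
\end{equation*}
\end{corollary3}

\begin{note}
Thus almost every class has a lift when $\lambda\to\infty$, however slowly, while a positive proportion have none when $|B_R|\sim|G_q|$. We do not obtain the higher moments, so the full Poisson law remains open.
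\end{note}

The collisions with a given value of $\tr(\gamma_1^{-1}\gamma_2)$ are counted by a measure on $X\times X$ supported on finitely many closed orbits. Duke's theorem [Du] describes its two marginals, but we need the joint distribution. We obtain it by Linnik's method, in the form given in [E-L-M-V], applied on a Hecke correspondence. The idea of treating a joint distribution in this way is due to Ellenberg, Michel and Venkatesh [E-M-V]. The bound for triples in \S4 is in the spirit of Khayutin's use of a sieve for correlations of torus orbits [Kh].

From now on $q\ge3$, and $|\cdot|$ is the Euclidean norm on vectors and matrices. Implied constants may depend on $W$, $\varepsilon$ and $\|\cdot\|$.

\section{The closed geodesics attached to a collision}
If $\gamma_1\equiv\gamma_2\pmod q$, write $\gamma_1^{-1}\gamma_2=I+qA$ and put $k=k(\gamma_1,\gamma_2):=-\det A$. The equation $\det(I+qA)=1$ says that $\tr A=qk$. Let $\mathcal A_k$ be the set of integer matrices of trace $qk$ and determinant $-k$, and set
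\begin{equation*}
t:=\tr(\gamma_1^{-1}\gamma_2)=2+q^2k,\qquad \Delta=\Delta_k:=k(q^2k+4)=(t^2-4)/q^2 .
\end{equation*}
For $k\ne0$ the number $\Delta$ is positive and not a square. We will use two elementary facts.
\begin{itemize}
\item[(a)] The condition $n\mid\Delta_k$ confines $k$ to $O(2^{\omega(n)})$ classes modulo $n$, because $(k,q^2k+4)$ divides $4$.
\item[(b)] A given field $\Q(\sqrt{\Delta_k})$ arises from only $O(\log q)$ values $|k|\le q^{O(1)}$, because $(t+q\sqrt\Delta)/2$ is a unit in it.
\end{itemize}

Let $k\neq0$, let $\pm$ be its sign, and define $\xi>1$ by $\xi+\xi^{-1}=|t|$. Put $a(s)=\diag(e^s,e^{-s})$ and $b=\diag(\xi^{1/2},\xi^{-1/2})$. A direct calculation gives
\begin{equation}\label{theta}
\Theta:=\frac{\pm b^2-I}{q}=|k|^{1/2}\,bJ,\qquad J:=\begin{cases}\diag(1,-1),&k>0,\\-I,&k<0.\end{cases}
\end{equation}
Each $A\in\mathcal A_k$ equals $h\Theta h^{-1}$ for some $h\in G$, which we call a \textit{frame} of $A$. It is unique up to right multiplication by $a(s)$ and $-I$.

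Identify $\Gamma h\in X$ with the lattice of row vectors $\Z^2h$. The frames of the elements of $\mathcal A_k$ project onto
\begin{equation*}
\cC_k:=\{y\in X:\ y\Theta\subset y\},
\end{equation*}
a finite union of periodic orbits of $a(s)$. Let $\mu_k$ be the measure $ds$ on $\cC_k$ and let $\ell_k$ be its total mass.

The map $A\mapsto[A_{21},A_{22}-A_{11},-A_{12}]$ identifies $\mathcal A_k$ with the set of all integral binary quadratic forms of discriminant $\Delta$, compatibly with the action of $\Gamma$. Dirichlet's class number formula therefore gives $\ell_k=\sqrt\Delta\,\cL_k(1)$, where
\begin{equation}\label{zagier}
\cL_k(s):=\sum_{df^2=\Delta}f^{1-2s}L(s,\chi_d)=\frac{\zeta(2s)}{\zeta(s)}\sum_{n\ge1}\frac{Z_k(n)}{n^s}=:\sum_{n\ge1}\frac{\beta_n(k)}{n^s}.
\end{equation}
Here $d$ runs over discriminants and $Z_k(n)$ is the number of roots of $x^2-qkx-k$ modulo $n$. For the middle identity see [Za] or [S-Y, \S2]. Siegel's theorem shows that
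\begin{equation}\label{siegel}
\ell_k=(q|k|)^{1+o(1)} .
\end{equation}
The next lemma follows the approach of [By] and [S-Y] to the prime geodesic theorem.

\begin{lemma2a}
For either sign, uniformly for $q^{\varepsilon}\le K\le q^{3/\varepsilon}$,
\begin{equation*}
\sum_{0<\pm k\le K}\cL_k(1)=(c_q+o(1))K,\qquad\sum_{0<\pm k\le K}\cL_k(1)^2\ll K .
\end{equation*}
\end{lemma2a}

\begin{proof}
Let $Q=q^{O(1)}$ be the largest $\Delta_k$ which occurs. By [Mo, Theorem 12.2], at most $O(Q^{9\eta}\log^{14}Q)$ primitive $L$-functions of conductor at most $Q$ vanish in the rectangle $\mathrm{Re}\,s\ge1-\eta$, $|\mathrm{Im}\,s|\le Q$. Fix $\eta$ so small that, by (b), these affect $O(K^{1/2})$ values of $k$. For the other $k$, the Borel--Carath\'eodory and three circles theorems give $\cL_k(s)\ll q^{o(1)}$ for $\mathrm{Re}\,s\ge1-\eta/2$, $|\mathrm{Im}\,s|\le Q/2$. A contour shift then yields
\begin{equation*}
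\cL_k(1)=\sum_n\frac{\beta_n(k)}{n}e^{-n/Y}+o(1),\qquad Y=K^{1/5}.
\end{equation*}
For every $k$, both $\cL_k(1)$ and this sum are $O(\log^2q)$, so the exceptional $k$ are harmless.

By \eqref{zagier}, $\beta_n(k)$ has period $n$ in $k$ and is at most $n$ in absolute value. In the two moments we may therefore replace $\beta_n$ and $\beta_n\beta_{n'}$ by their means over a period, at a total cost $O(Y^4)$.

Counting the solutions $(x,k)$ of $x^2\equiv k(1+qx)\pmod n$ shows that $Z_k(n)$ has mean $\prod_{p\mid n,\,p\nmid q}(1-1/p)$. So the means of the $\beta_n$ have Dirichlet series $\zeta(2s)\prod_{p\nmid q}(1-p^{-1-s})$. This converges absolutely at $s=3/4$, uniformly in $q$, and equals $c_q$ at $s=1$. The first assertion follows.

The mean of $\beta_n\beta_{n'}$ is multiplicative in $(n,n')$, and the mean of $\beta_p$ is $O(1/p)$. Moreover $|\beta_{p^i}(k)|$ is at most the sum of $p^j$ over those $j\le i/2$ with $p^{2j}\mid\Delta_k$. By (a) its mean square is $O((i+1)^2)$. Hence the second moment is $\ll K\prod_p(1+O(p^{-2}))$.
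\end{proof}

Finally we need to count pairs of matrices. Put $A_0=2A-(\tr A)I$ and $\langle A,A'\rangle=\frac12\tr(A_0A_0')$, so that $\langle A,A\rangle=\Delta$. The following is [E-L-M-V, Proposition 3.4], a bound for representations of a binary form by a ternary form, applied to the discriminant.

\begin{lemma2b}
Let $0<|k_1|,|k_2|\le q^{O(1)}$, $|x|\le q^{O(1)}$ and $x^2\neq\Delta_{k_1}\Delta_{k_2}$. The pairs $(A,A')\in\mathcal A_{k_1}\times\mathcal A_{k_2}$ with $\langle A,A'\rangle=x$ form at most $fq^{o(1)}$ classes under simultaneous conjugation by $\Gamma$, where $f^2$ is the largest square dividing $(\Delta_{k_1},2x,\Delta_{k_2})$.
\end{lemma2b}

\section{Proof of Theorem 1}
Put $K=R^2/q^2$, so that $K\ge q^{2\varepsilon}$ and $R^4/q^3=qK^2$. Write $S(W)=\sum_kS_k$ according to the value of $k(\gamma_1,\gamma_2)$. Since $t\ll R^2$, only $|k|\ll K$ occur.

We first remove $k=0$. In that case $A=n\,v(v^\perp)^T$, where $v$ is a primitive column vector, $v^\perp$ is its rotation by a right angle, and $n\ne0$. With $w=\gamma_1v$ we have $q|n||v||w|=|\gamma_2-\gamma_1|\ll R$. Given $v$ and $w$, the matrix $\gamma_1$ is determined modulo $\Z\,w(v^\perp)^T$. Therefore
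\begin{equation}\label{unipotent}
S_0\ll\sum_{0<|v|,|w|\ll R}\frac{R}{|v||w|}\cdot\frac{R}{q|v||w|}\ll qK\log^2q=o(qK^2).
\end{equation}

\subsection{Expressing $S_k$ as a period}
Let $\nu_k$ be the image of the probability measure $\mu_k/\ell_k$ under $y\mapsto(yb,y)$. It is a measure on $X\times X$, invariant under the diagonal action of $a(s)$. Fix a continuous $\theta\ge0$ of integral $1$ supported in $[0,1]$. With $e_1,e_2$ the standard column vectors, define
\begin{gather*}
\phi_k(g,h):=W\Big(\frac{gb^{-1}h^{-1}}R,\pm\frac{gbh^{-1}}R\Big)\theta(\log|he_1|),\\
F_k(\Gamma g,\Gamma h):=\sum_{\gamma,\gamma'\in\Gamma}\phi_k(\gamma g,\gamma'h),\qquad V(k):=\iint_{G\times G}\phi_k=\iint_{X\times X}F_k .
\end{gather*}

\begin{lemma31a}
For $k\neq0$ we have $S_k=\frac12\ell_k\int F_k\,d\nu_k$. Moreover $\sup|F_k|\ll r^3$, where $r:=R\,\xi^{-1/2}\asymp(K/|k|)^{1/2}$.
\end{lemma31a}

\begin{proof}
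A collision with invariant $k$ is the same as a pair $(\gamma_1,A)\in\Gamma\times\mathcal A_k$. If $h$ is a frame of $A$ and $g=\gamma_1hb$, then
\begin{equation}\label{frames}
\gamma_1=gb^{-1}h^{-1},\qquad\gamma_2=\pm gbh^{-1}.
\end{equation}
Unfolding the sum over $\gamma'$ turns $\ell_k\int F_k\,d\nu_k$ into the integral of $\sum_{\gamma_1}\phi_k(\gamma_1hb,h)$ over all frames $h$. Each $A$ has two lines of frames, and $\theta$ integrates to $1$ along each. This gives the identity.

On the support of $\phi_k$, the matrices $g\diag(\xi^{-1},1)h^{-1}$ and $g\diag(1,\xi^{-1})h^{-1}$ are $O(r)$. As $\xi\ge2$, taking linear combinations gives
\begin{equation}\label{support}
|ge_1||he_2|\ll r,\qquad|ge_2||he_1|\ll r,\qquad|he_1|\asymp1 .
\end{equation}
This region is bounded in terms of $r$, because $|ge_1||ge_2|\ge1$ for every $g\in G$. Write $g$ as a rotation times $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)a(s)$. Then $|ge_1|=e^s$ and $|ge_2|=e^{-s}\sqrt{1+x^2}$, and Haar measure is a multiple of $dx\,ds$ times the measure on rotations. So the volume of \eqref{support} is
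\begin{equation*}
\ll\iint\log_+\frac{O(r^2)}{\sqrt{1+x^2}\sqrt{1+x'^2}}\,dx\,dx'\ll r^3 .
\end{equation*}
Multiplying $g$ and $h$ on the left by elements near $I$ changes only the constants in \eqref{support}. Since $\Gamma$ is discrete, the sum defining $F_k$ has $O(r^3)$ non-zero terms.
\end{proof}

\begin{lemma31b}
If $\mathcal K$ is a set of at most $\delta K$ non-zero integers, with $0<\delta\le1$, then $\sum_{k\in\mathcal K}|S_k|\ll(\delta^{1/4}+o(1))\,qK^2$.
\end{lemma31b}

\begin{proof}
Lemma 3.1a gives $S_k\ll qK^{3/2}|k|^{-1/2}\cL_k(1)$. For $|k|\le q^\varepsilon$ use $\cL_k(1)\ll\log^2q$. For $q^{\varepsilon}<|k|\le\delta^{1/2}K$ use Lemma 2a and partial summation. For the remaining $k\in\mathcal K$ use $\sum\cL_k(1)\ll\delta^{1/2}K$, which follows from Lemma 2a and Cauchy's inequality.
\end{proof}

\subsection{Bounding $\nu_k$ at small scales}
Call $k$ \textit{admissible} if $q^\varepsilon\le|k|\le q^{3/\varepsilon}$ and $k$ has no square divisor exceeding $\log^2q$. Put
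\begin{equation*}
\rho=q^{-\eta},\qquad\eta=\min(1/2,\varepsilon/15),\qquad U_\rho=\{u\in G:|u-I|<\rho\}.
\end{equation*}
For $E\subset X\times X$ let $E^+=E\cdot(U_{7\rho}\times U_{7\rho})$.

\begin{lemma32}
Fix a compact $\Omega\subset X$. Uniformly for admissible $k$ and Borel sets $E\subset\Omega\times\Omega$,
\begin{equation*}
\nu_k(E)^2\le q^{o(1)}\,(m\times m)(E^+).
\end{equation*}
\end{lemma32}

\begin{proof}
Choose a maximal family of points $x_i\in\Omega$ for which the sets $x_iU_\rho$ are disjoint. The sets $x_iU_{3\rho}$ cover $\Omega$ with bounded multiplicity. If $P$ of the boxes $x_iU_{3\rho}\times x_{i'}U_{3\rho}$ meet $E$, then $P\rho^6\ll(m\times m)(E^+)$.

Suppose that $y\in\cC_k$ and that $(yb,y)$ lies in such a box, with $y=x_{i'}u$ and $u\in U_{3\rho}$. Then $\Lambda:=y\Theta u^{-1}$ is a sublattice of $x_{i'}$ of index $|k|$, and \eqref{theta} gives
\begin{equation}\label{hecke}
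|k|^{-1/2}\Lambda\in x_iJU_{7\rho}.
\end{equation}
Let $T$ be the operator which averages over the $\sigma(|k|)$ sublattices of index $|k|$, rescaled to covolume $1$. Its norm on the functions of mean zero in $L^2(X)$ is $O(|k|^{-1/5})$; see [C-O-U]. If $n_0$ sublattices of $x_{i'}$ satisfy \eqref{hecke}, then $T$ applied to the indicator function of $x_iJU_{9\rho}$ is at least $n_0/\sigma(|k|)$ on $x_{i'}U_\rho$. Integrating over this set gives
\begin{equation*}
n_0\ll\sigma(|k|)(\rho^3+|k|^{-1/5})\le q^{o(1)}|k|\rho^3 .
\end{equation*}
Thus the $y\in\cC_k$ with $(yb,y)\in E$ are covered by at most $q^{o(1)}P|k|\rho^3$ \textit{pieces}
\begin{equation*}
\cC(i',\Lambda):=\{y\in\cC_k:\ y=x_{i'}u\text{ and }y\Theta=\Lambda u\text{ for some }u\in U_{3\rho}\}.
\end{equation*}

We now bound $\Sigma:=\sum\mu_k(\cC(i',\Lambda))^2$. Each point lies in $O(1)$ pieces. Two points of one piece have the form $y=\Z^2h$ and $y'=yv$, with $v\in U_{7\rho}$ and $y'\Theta=y\Theta v$. Let $A,A'\in\mathcal A_k$ have the frames $h$ and $hv$. The last relation says that $\Z^2A'=\Z^2A$, so $A'A^{-1}$ is an integer matrix. With $k'=\Delta/k$ one computes
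\begin{equation*}
\tr(A'A^{-1})=2+k'v_{12}v_{21},\qquad\langle A,A'\rangle=\Delta(1+2v_{12}v_{21}).
\end{equation*}
Hence $j:=k'v_{12}v_{21}$ is an integer, $|j|\ll\rho^2|k'|$, and $\langle A,A'\rangle=\Delta+2kj$.

If $j=0$, then $A$ and $A'$ have a common eigenvector with the same irrational eigenvalue. Galois conjugation gives $A=A'$, so $v$ is diagonal. These pairs have $\mu_k\times\mu_k$-measure $O(\rho\ell_k)$.

If $j\neq0$, then Lemma 2b applies with $f^2\mid k\cdot(k',4j)$. As $k$ is admissible, $f\le(k',4j)\log q$. Summing over $j$, we find at most $q^{o(1)}\rho^2|k'|$ classes of pairs $(A,A')$. For a given class, a change of frames replaces $v$ by $a(-s)va(s')$, up to sign. Since $|v_{12}v_{21}|\ge1/|k'|$, this lies in $U_{7\rho}$ only if $|s-s'|\ll\rho$ and $|s|\ll\log q$. So each class has measure $O(\rho\log q)$.

Altogether $\Sigma\le q^{o(1)}(\rho\ell_k+\rho^3|k'|)$, and Cauchy's inequality gives
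\begin{equation*}
\ell_k^2\,\nu_k(E)^2\le q^{o(1)}P\rho^6\big(|k|\ell_k\rho^{-2}+\Delta\big).
\end{equation*}
By \eqref{siegel} and $\rho^{-2}\le q$, the last factor is at most $q^{o(1)}\ell_k^2$.
\end{proof}

\subsection{Equidistributing $\nu_k$}
The loss $q^{o(1)}$ in Lemma 3.2 is overcome by a large deviation estimate for the flow.

\begin{proposition33}
If $q\to\infty$ and $k$ is admissible, then $\nu_k\to m\times m$ weakly.
\end{proposition33}

\begin{proof}
By Duke's theorem, in the form [E-L-M-V, Theorem 2.3], the orbits attached to the primitive forms of a non-square discriminant $d$ equidistribute in $X$ as $d\to+\infty$. The set $\cC_k$ is the union of these packets over $d=\Delta/f^2$. Those with $d\le\Delta^{1/2}$ have total length $o(\ell_k)$, by \eqref{siegel}. So both marginals of $\nu_k$ tend to $m$.

Let $F$ be a real function in $C_c(X\times X)$ minus its mean, with $|F|\le1$, and let $\delta>0$. Choose a compact $\Omega$ with $\nu_k(\Omega^2)\ge1-\delta^2$ for large $q$. Put $\Omega_1=\Omega\overline{U_1}$ and $\Omega_2=\Omega_1\overline{U_1}$. For $w\in\R^2$ let $u(w)\in G\times G$ be the pair of lower unipotent matrices whose off-diagonal entries are the coordinates of $w$. Then $u(w)a(s)=a(s)u(e^{2s}w)$.

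Choose $0<\kappa<1/2$ so that $|F(zu(w))-F(z)|\le\delta$ for all $z$ and all $w\in[0,2\kappa]^2$. Expanding horocycle segments equidistribute in $X$, uniformly for initial points in a compact set (see [E-M]). So there is $s_0\ge1$ with
\begin{equation}\label{horocycle}
\Big|\kappa^{-2}\int_{[0,\kappa]^2}F(zu(w)a(s_0))\,dw\Big|\le\delta\qquad(z\in\Omega_2^2).
\end{equation}
Put $H=\lfloor\eta\log q/(4s_0)\rfloor$. Let $E$ be the set of $z\in\Omega^2$ such that
\begin{equation}\label{bad}
\Big|\sum_{j=1}^HF(za(js_0))\Big|>6\delta H,\qquad\#\{0\le j<H:za(js_0)\notin\Omega^2\}\le\delta H .
\end{equation}
Since $e^{2Hs_0}\rho\to0$, the points of $E^+$ satisfy \eqref{bad} for large $q$, with $5\delta H$ in place of $6\delta H$ and $\Omega_1$ in place of $\Omega$.

Let $w_0,\dots,w_{H-1}$ be independent and uniform in $[0,\kappa]^2$, and put $w=\sum_je^{-2js_0}w_j$. Given $z_0$, define $z_{j+1}=z_ju(w_j)a(s_0)$. Then
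\begin{equation*}
z_0u(w)a(js_0)\in z_j\,u([0,2\kappa]^2)\qquad(0\le j\le H).
\end{equation*}
Suppose that $z_0u(w)\in E^+$. Then $|\sum_{j=1}^HF(z_j)|>4\delta H$, and $z_j\notin\Omega_2^2$ for at most $\delta H$ indices $j<H$. By \eqref{horocycle}, the conditional expectations of $F(z_{j+1})$ given $z_j$ sum to at most $2\delta H$ in absolute value. So a martingale with $H$ increments, each bounded by $2$, exceeds $2\delta H$ in absolute value. By Azuma's inequality this has probability at most $2e^{-\delta^2H/2}$.

Integrating over $z_0$ gives $(m\times m)(E^+)\le2e^{-\delta^2H/2}$, which is bounded by a fixed negative power of $q$. Lemma 3.2 now shows that $\nu_k(E)\to0$. By the invariance of $\nu_k$ and Markov's inequality, the second condition in \eqref{bad} fails on a set of $\nu_k$-measure at most $\delta$. Using the invariance once more,
\begin{equation*}
\Big|\int F\,d\nu_k\Big|\le6\delta+\delta+\delta^2+o(1).\qedhere
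\end{equation*}
\end{proof}

\subsection{Summing over the traces}
Fix $\delta>0$. All but $o(K)$ of the integers $|k|\ll K$ are admissible. By Lemma 3.1b, the $k$ which are inadmissible or have $0<|k|<\delta K$ contribute $O((\delta^{1/4}+o(1))qK^2)$.

For $\delta K\le|k|\ll K$, the parameter $r$ stays in a compact subset of $(0,\infty)$, while $\xi\to\infty$. The functions $\phi_k$ are then equicontinuous and supported in one compact set, by \eqref{support}. Also $V(k)=V_\infty(k/K)+o(1)$ for a fixed continuous function $V_\infty$. Proposition 3.3 gives $\int F_k\,d\nu_k=V(k)+o(1)$ uniformly for the admissible $k$ in this range. By \eqref{unipotent} and Lemmas 3.1a and 2a,
\begin{equation}\label{total}
S(W)=\frac{c_q}2\int_{|k|\ge\delta K}\sqrt{\Delta_k}\,V(k)\,dk+O\big((\delta^{1/4}+o(1))qK^2\big),
\end{equation}
where $\Delta_k$ and $V(k)$ are defined for real $k$ by the same formulas.

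On the other hand, apply Weyl's integration formula to $g_1^{-1}g_2$, with the torus $\{\pm a(s)\}$. Since $dt=q^2dk$ and $\sqrt{t^2-4}=q\sqrt{\Delta_k}$, it gives
\begin{equation}\label{weyl}
\iint_{|\tr(g_1^{-1}g_2)|>3}W\Big(\frac{g_1}R,\frac{g_2}R\Big)dg_1\,dg_2=\frac{q^3}2\int_{|t|>3}\sqrt{\Delta_k}\,V(k)\,dk .
\end{equation}
The bound $V(k)\ll r^3$ shows that $|k|<\delta K$ contributes $O(\delta^{1/2}R^4)$ to \eqref{weyl}.

The omitted region $|\tr(g_1^{-1}g_2)|\le3$ contributes $o(R^4)$. Indeed, apart from a set of measure $O(R^3)$, the largest singular values $\sigma_1,\sigma_2$ of $g_1,g_2$ exceed $R^{1/2}$. In Cartan coordinates the trace is then $\sigma_1\sigma_2(\sin\vartheta\sin\vartheta'+O(1/R))$, with $\vartheta$ and $\vartheta'$ independent uniform angles.

Comparing \eqref{total} with \eqref{weyl}, using $c_q/q^3=1/|G_q|$, and letting $\delta\to0$ proves Theorem 1.

\section{Proof of Theorem 2}
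Now $K=R^2/q^2\asymp\lambda_0q$. We take $q$ large in terms of $\lambda_0$ and of a parameter $M$. Implied constants do not depend on $\lambda_0$.

\subsection{Reducing to a count of triples}
Call $k$ \textit{good} if
\begin{itemize}
\item[(i)] $|k|\ge K/M$;
\item[(ii)] whenever $f^2\mid\Delta_k$, either $f\le M$ or $q^{1/10}<f\le q^{7/4}$;
\item[(iii)] $\sum_{p\le q}\chi_{\Delta_k}(p)/p\le M$ and $\sum_{p\mid\Delta_k}1/p\le M$.
\end{itemize}
Among the integers $|k|\ll K$, the proportion which are not good tends to $0$ as $q\to\infty$ and then $M\to\infty$. For $M<f\le q^{1/10}$ this follows from (a). For $f>q^{7/4}$ it follows from (b), since then $\Delta_k/f^2\le q^{1/2+o(1)}$. In (iii) the primes above $q^{1/4}$ contribute $O(1)$. Over the other primes, the first sum has bounded mean square, because $\chi_{\Delta_k}(p)=\beta_p(k)$ has period $p$ and mean $O(1/p)$. The second sum has bounded mean by (a).

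For $\gamma_1\in B_R$ let $d(\gamma_1)$ be the number of $\gamma_2\in B_R$ which are congruent to $\gamma_1$ and have $k(\gamma_1,\gamma_2)$ good. By \eqref{second}, \eqref{unipotent} and Lemma 3.1b, we may fix $M=M(\delta)$ so that
\begin{equation}\label{first}
(1-\delta/3)\lambda_0^2|G_q|\le\sum_{\gamma_1}d(\gamma_1)\le(1+o(1))\lambda_0^2|G_q| .
\end{equation}

\begin{proposition41}
We have $\sum_{\gamma_1}d(\gamma_1)(d(\gamma_1)-1)\ll_MK^3$.
\end{proposition41}

Since $K^3\asymp\lambda_0^3|G_q|$, this bound, \eqref{first} and Cauchy's inequality show that $d(\gamma_1)\ge1$ for at least $(1-\delta)\lambda_0^2|G_q|/(1+C\lambda_0)$ matrices $\gamma_1$. This implies Theorem 2. It remains to prove the proposition, and from here on implied constants may depend on $M$.

\subsection{Sorting the triples into orbits}
We must count triples of distinct congruent matrices $\gamma_1,\gamma_2,\gamma_3\in B_R$ for which $k_1=k(\gamma_1,\gamma_2)$ and $k_2=k(\gamma_1,\gamma_3)$ are good. Put $k_3=k(\gamma_2,\gamma_3)\ll K$ and $\Delta_i=\Delta_{k_i}$. Write $\gamma_1^{-1}\gamma_2=I+qA$ and $\gamma_1^{-1}\gamma_3=I+qA'$. The orbits of triples under left and right multiplication by $\Gamma$ correspond to the conjugacy classes of pairs $(A,A')$. Expanding $\tr(\gamma_2^{-1}\gamma_3)$ gives
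\begin{equation*}
x:=\langle A,A'\rangle=q^2k_1k_2+2(k_1+k_2-k_3).
\end{equation*}
The commutator $AA'-A'A$ anticommutes with $A_0$, and its square is the scalar
\begin{equation*}
D(k_3):=\tfrac14(x^2-\Delta_1\Delta_2)=k_3^2-(q^2k_1k_2+2k_1+2k_2)k_3+(k_1-k_2)^2 .
\end{equation*}
This polynomial in $k_3$ has discriminant $\Delta_1\Delta_2$. If $h$ is a frame of $A$, then the product of the off-diagonal entries of $h^{-1}A'h$ is $-D(k_3)/\Delta_1$.

We have $D(k_3)\ne0$. Otherwise $A$ and $A'$ would share an irrational eigenvector, and hence would commute. The centralizer of $I+qA$ in the principal congruence subgroup is infinite cyclic, with a generator whose trace is at least $q^2-2$ in absolute value. One of the three quotients $\gamma_i^{-1}\gamma_j$ would be a proper power of this generator or of its inverse. Its trace would be $\gg q^4$ in absolute value, whereas it is $O(R^2)$.

Next we count the triples of one orbit which lie in $B_R^3$. As in \eqref{frames}, the triples of the orbit are
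\begin{equation*}
(gb^{-1}h^{-1},\ \pm gbh^{-1},\ gch^{-1}),
\end{equation*}
where $c\in G$ is fixed and $(g,h)$ runs over one left orbit of $\Gamma\times\Gamma$. Here $|c_{12}c_{21}|=q^2|D(k_3)|/\Delta_1\gg|D(k_3)|/K^2$. By (i) and \eqref{support}, the first two matrices lie in $B_R$ only if $(g,h)=(g_0a(s),h_0a(s))$ with $(g_0,h_0)$ in a fixed compact set. The third then requires $|c_{12}|e^{2s}+|c_{21}|e^{-2s}\ll R$. Each unit interval of $s$ accounts for $O(1)$ triples.

Let $\partial(k_3)$ be the distance from $k_3$ to the nearer root of $D$. The roots are $\sqrt{\Delta_1\Delta_2}\gg q^2K^2$ apart, so $|D(k_3)|\gg q^2K^2\partial(k_3)$. As also $|D(k_3)|\ge1$, the number of triples of the orbit in $B_R^3$ is
\begin{equation}\label{weight}
\ll1+\log_+\frac{q^2K^3}{|D(k_3)|}\ll\min\Big(\log q,\ 1+\log_+\frac K{\partial(k_3)}\Big).
\end{equation}

Given $k_1$, call $k_2$ \textit{exceptional} if $\Delta_1\Delta_2$ is a square or if $f^2\mid(\Delta_1,\Delta_2)$ for some $f>M$.

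\subsection{Treating the exceptional $k_2$ by Lemma 2b}
By (ii), (a) and (b), there are at most $Kq^{-1/5+o(1)}$ exceptional $k_2$ for each $k_1$. The number $f$ of Lemma 2b satisfies $f^2\mid\Delta_1$, so it takes $q^{o(1)}$ values, all at most $q^{7/4}$. Given $f$, there are $O(K/f^2+1)$ choices of $k_3$, and by (a) at most $q^{o(1)}(K/f^2+1)$ choices of $k_2$. Separating $f\le\sqrt K$ from $f>\sqrt K$ and using \eqref{weight}, we find that each $k_1$ contributes at most
\begin{equation*}
q^{o(1)}\big(K^2q^{-1/5}+q^{7/4}\big)=o(K^2)
\end{equation*}
triples with $k_2$ exceptional.

\subsection{Treating the other $k_2$ by the sieve}
Define a multiplicative function $\psi$ by $\psi(p)=0$ if $p$ is odd and $\chi_{\Delta_1}(p)=-1$, and by $\psi(p^i)=i+1$ for all other prime powers. We claim that, for $k_2$ not exceptional, the number of classes $(A,A')$ with given $k_1,k_2,k_3$ is $O(\psi(|D|))$, where $D=D(k_3)$.

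If such a pair exists, then $A_0$ and $AA'-A'A$ exhibit $M_2(\Q)$ as the quaternion algebra $(\Delta_1,D)$. All its Hilbert symbols are trivial, so no prime with $\psi(p)=0$ divides $D$ exactly once. Thus $\psi(|D|)$ is the number of divisors of $D$. Any two such pairs are conjugate under $\mathrm{GL}_2(\Q)$, by the Skolem--Noether theorem. So there are at most $2\prod_pn_p$ classes, where $n_p$ is the number of vertices of the tree of $\mathrm{PGL}_2(\Q_p)$ whose lattices are stable under both $A$ and $A'$.

If two of these vertices are at distance $i$, then $A$ and $A'$ are simultaneously triangular modulo $p^i$, and so $p^i\mid D$. Moreover, if the order $\Z_p[A]$ has conductor $p^e$, the vertices stable under $A$ are those within distance $e$ of a vertex, an edge or a line. The same holds for $A'$. Let $e$ be the smaller of the two exponents. A ball of radius $e$ has at most $3p^e$ vertices, so
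\begin{equation*}
n_p\le\mathrm{ord}_p(D)+1\quad\text{if }e=0,\qquad n_p\le3p^e(\mathrm{ord}_p(D)+1)\quad\text{if }e>0.
\end{equation*}
Since $p^{2e}\mid(\Delta_1,\Delta_2)$, the product of the $p^e$ is at most $M$. This proves the claim.

We now use the Nair--Tenenbaum sieve bound in the uniform version of Henriot [He, Theorem 5]. Let $D$ be a monic irreducible quadratic polynomial with integer coefficients of size $y^{O(1)}$, having $Z(n)$ roots modulo $n$. Let $\psi\ge0$ be multiplicative and bounded by the divisor function. Then, for any interval $\mathcal I$ of length $y$ with endpoints of size $y^{O(1)}$,
\begin{equation*}
\sum_{j\in\mathcal I}\psi(|D(j)|)\ll y\prod_{2<p\le y}\Big(1-\frac{Z(p)}p\Big)\sum_{n\le y}\frac{\psi(n)Z(n)}n .
\end{equation*}
Our $D$ is irreducible because $k_2$ is not exceptional. For $p\nmid2\Delta_1\Delta_2$ we have $Z(p^i)=1+\chi_{\Delta_1}(p)\chi_{\Delta_2}(p)$, and therefore
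\begin{equation*}
(\psi(p)-1)Z(p)=\chi_{\Delta_1}(p)+\chi_{\Delta_2}(p).
\end{equation*}
For the other primes $Z(p)\le2$ and $Z(p^i)\ll p^{i/2}$, so their Euler factors are $1+O(1/p)$. By (iii), we conclude that
\begin{equation}\label{sieve}
\sum_{k_3\in\mathcal I}\psi(|D(k_3)|)\ll y\qquad(\sqrt K\le y\ll K).
\end{equation}

Sum the weight \eqref{weight} against $\psi(|D(k_3)|)$. The range $\partial(k_3)\le\sqrt K$ gives $K^{1/2}q^{o(1)}$ by the divisor bound. The range $\partial(k_3)\ge K$ gives $O(K)$ by \eqref{sieve}. In between, the range $\partial(k_3)\asymp2^{-j}K$ gives $O((1+j)2^{-j}K)$. So each of the $O(K^2)$ pairs $(k_1,k_2)$ accounts for $O(K)$ triples. Together with \S4.3 this proves Proposition 4.1, and with it Theorem 2.

\end{document}
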